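\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\m}{\mathfrak m}
\newcommand{\A}{\mathscr A}
\newcommand{\Ah}{\widehat{\mathscr A}}
\newcommand{\HH}{\mathcal H}
\newcommand{\M}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\iip}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\CS}{CS}

\swapnumbers
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{ulemma}{Lemma}
\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\title[Perturbation theory and quantum invariants]
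{Chern-Simons perturbation theory and the asymptotics of quantum invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Feynman integrals of Axelrod and Singer compute, to all orders,
the large level expansion of the $SU(2)$ Witten-Reshetikhin-Turaev invariant at
every acyclic flat connection on every closed oriented $3$-manifold. The leading
coefficient is half the square root of the Reidemeister torsion, up to an eighth
root of unity. For an integral homology sphere whose irreducible flat connections
are all acyclic, this gives the complete asymptotic expansion of the invariant.
\end{abstract}

\maketitle

\section{Introduction}

Chern-Simons theory on a closed oriented $3$-manifold $M$ has two mathematical
definitions. One is the sequence of numbers constructed by Reshetikhin and Turaev
\cite{RT} from a surgery presentation. The other is the formal series constructed
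by Axelrod-Singer \cite{AS} and Kontsevich \cite{Kon} from Feynman graphs, by
expanding around a flat connection. Witten's functional integral \cite{Wit89}
predicts that the second describes the asymptotics of the first. This paper proves
the prediction for $SU(2)$, at every flat connection where Axelrod and Singer
define their series.

In the Batalin-Vilkovisky quantisation of Costello \cite{Cos}, this series
corresponds to the constant term of the effective action. That paper works modulo
constants, and at an acyclic connection the constant is all there is.

\subsection{}
Let $r\ge 3$ be an integer, and put $h=2\pi/r$ and $\hbar=ih$. If $a$ is a linear
combination of framed links in $M$, let $Z_r(M,a)$ be the
Witten-Reshetikhin-Turaev invariant at level $r-2$, with links coloured by $\C^2$.
We use the Kauffman variable $-e^{\hbar/4}$, the canonical $2$-framing, and the
normalisation $Z_r(S^1\times S^2)=1$. The \emph{classical function} of a link is
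the product over its components of minus the trace of the holonomy. It is a
function on the $SL_2(\C)$ character variety of $M$.

A flat $SU(2)$ connection $\rho$ is \emph{acyclic} if $H^*(M,\g_\rho)=0$, where
$\g=\mathfrak{su}(2)$. It has a Chern-Simons invariant
$$
\CS(\rho)=\frac1{8\pi^2}\int_M\tr\left(A\,dA+\tfrac23A^3\right)\in\R/\Z
$$
and an adjoint Reidemeister torsion $\tau(M,\rho)>0$. Our convention is that a
mapping torus with monodromy $\phi$ has torsion
$\prod_j|\det(1-\phi\mid H^j)|^{(-1)^j}$.

Let $Z^{AS}(M,\rho,a)\in\C[[\hbar]]$ be the Axelrod-Singer series in the canonical
$2$-framing, with the Wilson loop $a$ inserted. Its coefficients are sums over
graphs of integrals over configuration spaces of $M$. The definition is recalled
in section \ref{sec:rules}. We omit $a$ when the link is empty.

\subsection{}
The number $Z_r(M)$ receives contributions from all flat connections. To isolate
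one of them, we insert Wilson loops which approximate its characteristic function.

Choose a Heegaard surface. Links in a collar of the surface can be multiplied by
stacking. An acyclic $\rho$ is an isolated point of the character variety, so
there is a linear combination $e$ of such links whose classical function is $1$ at
$\rho$ and $0$ at every other character of $M$. Let $p_K(t)$ be the polynomial of
degree $2K-1$ which is $0$ modulo $t^K$ and $1$ modulo $(t-1)^K$.

\begin{thmA}
Let $\rho$ be an acyclic flat $SU(2)$ connection on a closed, connected, oriented
$3$-manifold $M$. There is an eighth root of unity $\zeta$ such that, for every
link $a$ in the collar, every $m$, and all sufficiently large $K$,
$$
Z_r\bigl(M,a\,p_K(e)\bigr)=\frac{\zeta}{2}\sqrt{\tau(M,\rho)}\;
e^{2\pi ir\CS(\rho)}\,Z^{AS}(M,\rho,a)+O(r^{-m}).
$$
Here the series is truncated at order $m$ and evaluated at $\hbar=2\pi i/r$.
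\end{thmA}

These contributions add up as one would hope.

\begin{thmB}
Let $M$ be an integral homology sphere all of whose irreducible flat $SU(2)$
connections are acyclic. Then, to all orders in $1/r$,
$$
Z_r(M)\simeq\sqrt{\frac2r}\,\sin\frac\pi r\;\operatorname{Oh}_M(\hbar)
+\sum_{\rho}\frac{\zeta_\rho}{2}\sqrt{\tau(M,\rho)}\;
e^{2\pi ir\CS(\rho)}\,Z^{AS}(M,\rho),
$$
where $\operatorname{Oh}_M$ is the Ohtsuki series, the sum is over irreducible
flat connections, and $\zeta_\rho^8=1$.
\end{thmB}

\begin{remark}
The root of unity is expected to be given by a spectral flow \cite{FG}. We do not
prove this. Nor do we treat other gauge groups, or connections with cohomology
other than the trivial connection in theorem B.
\end{remark}

\subsection{}
Witten's prediction was made precise, and tested numerically, by Freed and Gompf
\cite{FG}. Asymptotic expansions have since been established for several families
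of manifolds. These include lens spaces and torus bundles \cite{Jef}, various
other mapping tori \cite{And,Cha}, Dehn fillings of the figure eight knot
\cite{ChM}, and Seifert fibred homology spheres \cite{AHL}. Several of these
papers identify the leading coefficient with the torsion. Detcherry \cite{Det}
finds the leading asymptotics for pairs of handlebodies containing graphs with
large generic colours.

These works do not identify the higher coefficients with Feynman integrals.
Costello, Francis and Gwilliam \cite{CFG} relate the perturbative theory to
quantum invariants of links. For closed manifolds the comparison is stated as an
open problem in \cite{MW,Mos}.

\subsection{Sketch of the proof}
Cut $M$ along a Heegaard surface $\Sigma$. Let $\M$ be the moduli space of
irreducible flat $SU(2)$ connections on $\Sigma$, and $L\subset\M$ the Lagrangian
of a handlebody. The exact theory gives a representation of the skein algebra $\A$
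of $\Sigma$, and a vector for the handlebody. We first show that Feynman graphs
give the same kind of structure. There is a bundle of $\A$-modules on $\M$, with a
connection, and the handlebody gives a horizontal section along $L$.

In either theory we can now perform the following experiment. Localise the
handlebody state near a point of $L$. Move it around $\M$ using Dehn twists and
Hamiltonians from $\A$, bring it back to $L$, and pair it with the handlebody
again. When the route is deformed, the logarithmic derivative of the result can be
computed using only relations in $\A$. So the ratio of the exact and perturbative
answers does not change.

As $\M$ is simply connected, this ratio depends only on the Dehn twists used, and
not on the flat connection. Relations in the mapping class group show that, once
framings are accounted for, it does not depend on the twists either. It is then
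determined by a single example. We use a flat manifold, on which every Feynman
integrand vanishes.

Several ingredients are borrowed. Propagators of finite rank across a surface were
used by Kuperberg and Thurston \cite{KT}; for other treatments of gluing see
\cite{CMR,Iac}. Our connection is of the kind introduced by Fedosov \cite{Fed},
and Mnev and Wernli \cite{MW} prove a related horizontality theorem on closed
manifolds. The use of annihilating skeins to study quantum states comes from
\cite{ChM}, and the propagation of wave packets goes back to Hepp \cite{Hep}.
Section \ref{sec:level} is a version of the physicists' argument that the
integrality of the level protects it from renormalisation.

\subsection{Conventions}
All sequences of numbers, vectors or operators indexed by $r$ are bounded by some
power of $r$. A sequence is \emph{negligible} if it is $O(h^m)$ for all $m$, and
$\simeq$ denotes equality modulo negligible sequences. By Borel's lemma, a formal
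Laurent series in $h^{1/2}$ defines a sequence up to $\simeq$. We write $\doteq$
for $\simeq$ up to an eighth root of unity independent of $r$.

\section{Feynman rules}\label{sec:rules}

This section recalls standard material. We call the loop parameter $\nu$. That it
may be identified with $\hbar$ will be proved in section \ref{sec:level}.

\subsection{Propagators}
Let $X$ be an oriented Riemannian $3$-manifold with a flat connection $A$. Put
$S=-4\pi^2\CS$, so that $e^{S/\hbar}=e^{2\pi ir\CS}$, and write
$$
S(A+\alpha)=S(A)+\tfrac12B(\alpha,\alpha)+\tfrac16I(\alpha,\alpha,\alpha).
$$
We regard $B$ and $I$ as graded symmetric forms on $\Omega^*(X,\g)[1]$. This fixes
all signs in the Feynman rules.

Let $\mathsf C\in\g\otimes\g$ be inverse to the trace form. Let $\omega$ be the
angular $2$-form on the unit sphere bundle of $X$ determined by the Levi-Civita
connection \cite{AS,BC}. It is closed, and odd under the antipodal map.

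Let $\varrho$ be the distance to the diagonal, regarded as a function on the real
blow-up of $X\times X$. A form on the interior is \emph{small} if its coefficients,
with respect to smooth forms and $d\varrho/\varrho$, are locally $O(\varrho^\eps)$
for some $\eps>0$, and remain so under differentiation by vector fields tangent to
the boundary. A form is \emph{tame} if it is the sum of a small form and a smooth
form on $X\times X$. A tame form can be restricted to the diagonal. The facts we
need about tame forms are proved in the appendix.

\begin{definition}
A propagator is a closed, graded symmetric, $\g\boxtimes\g$-valued $2$-form $P$ on
the complement of the diagonal in $X\times X$, which near the diagonal is
$\omega\otimes\mathsf C$ plus a tame form. We write $\xi$ for the restriction of
this tame form to the diagonal.
\end{definition}

Here $\omega$ is normalised so that $P$ is a kernel for $-B^{-1}$. On a closed
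manifold with an acyclic connection, the Hodge propagator is an example
\cite[II, section 4]{AS}.

\subsection{Amplitudes}
Suppose given a propagator, a closed $\g$-valued $1$-form, and a framed link.
Consider graphs, not necessarily connected, with trivalent vertices in $X$,
univalent vertices on the link, and legs. Put $\nu^{-1}I$ at each trivalent vertex
and the given $1$-form on each leg. Put $\nu P$ on each edge, or $\nu\xi$ if the
edge is a loop. Vertices on the link are inserted into minus the trace of the
holonomy of $A$. Integrate over the positions of the vertices, and sum over graphs
with the usual symmetry factors.

The \emph{amplitude} is this sum multiplied by $\exp(-\beta'\operatorname{tor})$.
Here $\operatorname{tor}$ is the total torsion of the framing of the link, and
$\beta'$ is given by the next proposition.

\begin{proposition}\label{stokes}
There are universal series $\beta,\beta'\in\nu\R[[\nu]]$ with the following
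property. Suppose given a family of the above data over $[0,1]$, with $A$ fixed,
in which the propagator and the $1$-form are closed on the total spaces. Suppose
the metric varies only in a compact set, and all integrands have compact support.
Then the amplitudes at the two ends differ by the factor
$\exp\bigl(\beta\int_{X\times[0,1]}p_1\bigr)$, where $p_1$ is the Pontryagin form.
\end{proposition}

\begin{proof}
This is the argument of \cite{AS,Kon,BC}, extended to links in \cite{BT,AF,BC} and
to legs in \cite{CM}. We recall it to show that it is local in $X$.

Apply Stokes' theorem on the compactified configuration spaces. On a boundary face
some vertices collapse, and each edge between them carries either
$\omega\otimes\mathsf C$ or $\xi$. Let $\Gamma$ consist of the collapsing vertices
and the edges of the first kind.

Faces where $\Gamma$ is a single edge joining two trivalent vertices cancel, by
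the Jacobi identity. Faces where it is a single edge joining a trivalent vertex to
the link cancel against those where it is two isolated vertices on the link. On
any other face, the integral vanishes for reasons of dimension if $\Gamma$ is
disconnected, or if a trivalent vertex meets only one edge of $\Gamma$. It
vanishes by Kontsevich's involution $z\mapsto x+y-z$ if a trivalent vertex meets
exactly two.

There remain the faces where a whole component without legs collapses. The sum of
their fibre integrals is a universal closed form, obtained from the connection on
$TX$ by Chern-Weil theory. For components disjoint from the link it is a multiple
of $p_1$. For the others it is a multiple of the pull-back of $\omega$ by the unit
tangent to the link, and this is a multiple of the variation of
$\operatorname{tor}$.
\end{proof}

For a closed Riemannian $M$, put $\CS_{grav}(M)=\int_Yp_1-3\operatorname{sign}Y$,
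where $\partial Y=M$ and the metric is a product near the boundary. If $\rho$ is
acyclic, then $Z^{AS}(M,\rho,a)$ is by definition the amplitude without legs,
multiplied by $\exp(-\beta\CS_{grav}(M))$.

\section{Gluing}

\subsection{Collars}
Fix a closed oriented surface $\Sigma$ of genus $g\ge3$. For an irreducible flat
connection, $H^*(\Sigma,\g)$ is concentrated in degree one, and has dimension
$2n=6g-6$. A path $\phi(t)$ of closed $1$-forms is a field on $\Sigma\times\R$. We
normalise the Atiyah-Bott symplectic form $\Omega$ by
$$
B(\phi,\phi)=\int\Omega(\phi,\dot\phi)\,dt.
$$
Fix a real symplectic vector space $(V,\Omega)$ of dimension $2n$, with
coordinates $u^a$, and let $\pi=\Omega^{-1}$. If $\iota$ is a linear map from $V$
to $1$-forms and $\sigma\in V\otimes V$, we write $\sigma(\iota,\iota)$ for the
kernel $\sigma^{ab}\iota_a(x)\iota_b(y)$.

\begin{definition}
A collar $D$ consists of a metric and an irreducible flat connection $A$ on
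$\Sigma$, a map $\iota$ from $V$ to closed $1$-forms inducing a symplectic
isomorphism $V\cong H^1(\Sigma,\g)$, and a propagator $P_D$ on $\Sigma\times\R$,
such that
\begin{enumerate}
\item $P_D$ is pulled back from $\Sigma\times\Sigma\times\R$ using $t_y-t_x$, and
changes sign under $t\mapsto-t$;
\item $P_D=\frac12\pi(\iota,\iota)$ when $t_y-t_x$ is large.
\end{enumerate}
\end{definition}

Such a propagator always exists. Choose a form on $\Sigma^2\times\R$ with the
right singularity and the right behaviour at infinity. Its differential has a
class in $H^3_c(\Sigma^2\times\R,\g\boxtimes\g)=V\otimes V$. This class is the
difference between $\pi$ and the class of the diagonal, and so is zero. Subtract a
compactly supported primitive, and average over the two symmetries.

This choice, like those below, amounts to solving a linear equation in a complex
whose cohomology has constant rank. So it can be made smoothly in parameters, or
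with coefficients in an Artinian $\R$-algebra. All our constructions commute with
passing from a smooth family to its jets.

\subsection{Cylinders and handlebodies}
Let $D_-,D_+$ be collars with the same connection, whose maps $\iota_\pm$ agree in
cohomology. Give $X=\Sigma\times\R$ a metric which agrees with theirs at the two
ends. A \emph{gauge fixing} on this cylinder consists of closed forms $\iota$ on
$X$ equal to $\iota_\pm$ at the ends, and a propagator $P$ with two properties. It
equals $P_{D_\pm}$ when both points are far out in the same end, and it equals
$\frac12\pi(\iota,\iota)$ when $t_y-t_x$ is large. We put $\iota(u)$ on the legs,
so the amplitude is a formal function of $u\in V$.

Next let $X=(\Sigma\times(-\infty,0])\cup H$, where $H$ is a handlebody, and put
$t=0$ on $H$. Let $D$ be a collar whose connection extends flatly over $H$, and
let $\Lambda\subset V$ be the Lagrangian $H^1(H,\g)$. Choose a Lagrangian
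complement $\Lambda'$. There is a unique symmetric tensor $\sigma$ with
$$
\pi_+:=\tfrac12\pi+\sigma\in\Lambda'\otimes\Lambda .
$$
A gauge fixing now consists of a closed extension of $\iota|_\Lambda$ to $X$, and
a propagator which is $P_D+\sigma(\iota,\iota)$ far out in the end and
$\pi_+(\iota,\iota)$ when $t_y-t_x$ is large. The amplitude is a function on
$\Lambda$, which we extend to $V$ so as to be constant along $\Lambda'$. For a
handlebody attached at the other end we use the same $\sigma$, and exchange the
roles of $\Lambda$ and $\Lambda'$.

Adding $\sigma(\iota,\iota)$ to the propagator on a cylinder applies the operator
$\exp(\frac\nu2\sigma^{ab}\partial_a\partial_b)$ to its amplitude. We do this
before gluing a cylinder to a handlebody.

\begin{lemma}\label{glue}
Gauge fixings exist, and their amplitudes are well defined. The amplitude is
independent of the gauge fixing and invariant under isotopy of the link. It
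depends on the metric as in Proposition \ref{stokes}. If two pieces with
amplitudes $G_1,G_2$ are glued along a collar, the union has amplitude
$$
G_1\exp\bigl(\nu\,\overleftarrow{\partial_a}\,\varpi^{ab}\,
\overrightarrow{\partial_b}\bigr)G_2 ,
$$
restricted to those $u$ which extend over the union. Here $\varpi=\frac12\pi$ for
two cylinders, and $\varpi=\pi_+$ otherwise.
\end{lemma}

\begin{proof}
In both cases $H^*_c(X,\g)$ is concentrated in degree $2$, so
$H^*_c(X\times X,\g\boxtimes\g)$ is concentrated in degree $4$. The propagator is
prescribed outside a compact set. The obstruction to its existence lies in
$H^3_c(X\times X)=0$. Two choices of $\iota$ differ by the differential of a
compactly supported function, so they are joined by a closed form on
$X\times[0,1]$. The obstruction to joining the propagators lies in
$H^3_c(X\times X\times(0,1))=0$.

Let $\ell$ be a length beyond which the long range formula for $P$ holds. Given a
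configuration of vertices, divide it into clusters at the gaps in $t$ longer than
$\ell$. An edge between two clusters is a sum of products of $1$-forms. So a
cluster of $k$ trivalent vertices carries a form of degree $3k$. If the cluster
lies where the data are those of a collar, this form is pulled back from the
quotient by translations, which has dimension $3k-1$. It therefore vanishes.

Thus all integrands have compact support, in families as well, and Proposition
\ref{stokes} applies.

Now join two pieces by a neck which is long compared with $\ell$ times the number
of vertices. Patch the two propagators, using $\varpi(\iota,\iota)$ for pairs of
points separated by the neck. By the same argument, the integrand vanishes unless
every vertex is near one piece or the other. Summing over the edges which cross
the neck gives the formula.
\end{proof}

\subsection{The skein relation}

\begin{proposition}\label{skein}
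There is a universal series $\hbar(\nu)=\nu+O(\nu^2)$, with real coefficients,
such that all the amplitudes above satisfy the Kauffman bracket relations with
variable $-e^{\hbar(\nu)/4}$.
\end{proposition}

\begin{proof}
Regard $\C^2$ as an odd vector space with its invariant pairing. Then the Feynman
rule for $-\tr$ is local, and needs no orientation of the link.

Consider graphs with at most $k$ vertices. By Lemma \ref{glue}, we may suppose
that $X$ contains a Euclidean ball of radius much larger than $4^k$, on which
$A=0$, $\iota=0$ and $P$ is the Gauss propagator. We may suppose that the links
differ only in the unit ball, and that in the surrounding shell they consist of
four radial strands with constant framing.

Choose a smooth non-decreasing radial function $\ip x\ge\frac12$. It should equal
$|x|$ from radius $1$ until near the boundary of the ball, and be constant near
and beyond the boundary. Choose $\chi:\R\to[0,1]$ equal to $0$ below $\frac14$ and
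to $1$ above $\frac12$. Pull $P$ back by
$$
(x,y)\mapsto\bigl(\chi(\ip x/\ip y)\,x,\ \chi(\ip y/\ip x)\,y\bigr).
$$
This map preserves the complement of the diagonal and is the identity near the
diagonal, so we get a new gauge fixing. The new $P$ has degree zero in $x$ when
$\ip y\ge4\ip x$. On the shell it is pulled back from the quotient by dilations.

Every configuration has a gap of ratio $4$ in the shell. If an edge crosses such a
gap, the vertices inside the gap carry a form of less than top degree, and the
integrand vanishes. A cluster lying between two gaps also contributes zero, by
dilation invariance.

The amplitude is therefore the contraction of an outer factor, which is the same
for all the links, with a universal invariant tensor in
$(\C^2)^{\otimes4}[[\nu]]$. The space of invariant tensors has rank two, and the
two crossingless tangles give a basis. Hence a crossing is a combination of its
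two smoothings, with universal real coefficients $a_1,a_2=-1+O(\nu)$. In the same
way, a small circle contributes a universal factor $a_0=-2+O(\nu)$.

Closing up the second Reidemeister move in two ways gives $a_1a_2=1$ and
$a_0=-a_1^2-a_2^2$. Define $\hbar(\nu)$ by $a_1=-e^{\hbar(\nu)/4}$. A positive and
a negative curl then differ by $\frac32\hbar(\nu)$ to first order. By Gauss's
formula for the linking number they also differ by $\nu$ times the Casimir of
$\C^2$, which is $\frac32$.
\end{proof}

We invert this series, and from now on regard $\nu$ as a power series in
$\hbar=ih$.

\subsection{The skein algebra}\label{sec:skeinalg}
Let $\A$ be the Kauffman bracket skein algebra of $\Sigma$, over the ring of
convergent power series in $h^{1/2}$. It is free on the multicurves, and its
commutators are divisible by $h$. By \cite{Bul,PS}, $\A/h^{1/2}$ is the ring of
$SL_2(\C)$ characters of $\Sigma$. Fix simple closed curves $\gamma_j$ which
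generate this ring.

For $x\in\M$, let $\m=\m_x$ be the kernel of evaluation at $h=0$ and $x$. Let
$\Ah_x$ be the $\m$-adic completion of $\A$. Put
$$
y_j=\gamma_j-\gamma_j(x),\qquad N_x=\sum_jy_j^2 .
$$

The skein module of $H$ is free, and is a quotient $\A/J$ by a left ideal. So $J$
reduces onto the ideal of the character variety of $H$. Let $L\subset\M$ consist
of the connections which extend over $H$. At a point $x\in L$, the differentials
of elements of $J$ span the annihilator of $T_xL$. The mirror image of $H$ gives a
right ideal $J^*$ with the same property.

Let $W=\C[[u,h^{1/2}]]$, with the Moyal product $\star$ given by
$\varpi=\frac12\pi$ in Lemma \ref{glue}. Fix a collar at $x$. The amplitudes of
links in $\Sigma\times\R$ define a homomorphism $\A\to W$. No negative powers of
$\nu$ occur, because components of a graph which miss the link contribute zero.
The constant and linear terms of the amplitude of $a$ are the value and the
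differential of its classical function.

The character variety is smooth at $x$. Thus $\Ah_x$ is topologically spanned by
the ordered monomials in $h^{1/2}$ and $2n$ suitable $y_j$. Their images form a
topological basis of $W$. It follows that
$$
\Ah_x\cong W .
$$

\subsection{Spaces of states}
Give $u$ weight $1$ and $\nu$ weight $2$. A graph with $k$ vertices then has
weight $k$. So any amplitude is a power series in $h^{1/2}$ whose coefficients are
polynomials in $u/(\nu/i)^{1/2}$. It acts by Weyl quantisation on
$\mathcal S'(\R^n)((h^{1/2}))$, where $\mathcal S'$ denotes tempered
distributions.

We use the following facts about this representation \cite{LV}. A Lagrangian
$\Lambda\subset V$ with a half-density determines a distribution $\delta_\Lambda$,
up to an eighth root of unity. It spans the distributions killed by the linear
functions vanishing on $\Lambda$, and is natural under metaplectic operators. If
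$\Lambda'$ is transverse to $\Lambda$, then $\delta_{\Lambda'}$ can be paired with
any polynomial applied to $\delta_\Lambda$. Up to an eighth root of unity,
$\ip{\delta_{\Lambda'},\delta_\Lambda}$ is $(2\pi)^{-n/2}$ times the symplectic
pairing of the two half-densities. We shall ignore locally constant eighth roots
of unity, including the sign of a metaplectic operator.

A cylinder between two collars over $x$ thus defines an operator. If the two
identifications of $V$ with $T_x\M$ differ, we include the corresponding
metaplectic operator.

Fix a metric on $\Sigma$. By Lemma \ref{glue}, the operators of product cylinders
satisfy the cocycle condition and intertwine the actions of $\A$. They are the
transition functions of a bundle $\HH$ on $\M$, whose fibre $\HH_x$ is a module
over $\Ah_x$. The mapping cylinder of a diffeomorphism $\phi$, with a chosen
metric, gives operators
$$
U^{pert}_\phi:\HH_x\to\HH_{\phi x},\qquad U^{pert}_\phi a=\phi(a)\,U^{pert}_\phi .
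$$

For $x\in L$, give $\Lambda=T_xL$ the square root of the Reidemeister torsion of
$H$. Let $\Psi(x)\in\HH_x$ be the amplitude of $H$ applied to $\delta_\Lambda$.
The mirror handlebody gives a covector $\Psi'(x)$ in the same way.

The product defined by $\pi_+$ is the Moyal product written in the ordering which
puts the linear functions vanishing on $\Lambda$ to the right, and those vanishing
on $\Lambda'$ to the left. A change of $\Lambda'$ adds a term in
$\operatorname{Sym}^2\Lambda$ to the propagator, which is exactly the
corresponding change of ordering. So $\Psi$ is independent of $\Lambda'$.

In these terms, Lemma \ref{glue} says that gluing a cylinder to $H$ applies its
operator to $\Psi$. In particular $J\Psi=0$ and $\Psi'J^*=0$, by Proposition
\ref{skein}. The lemma also says that the amplitude of a closed manifold is the
pairing of its two halves, divided by $\ip{\delta_{\Lambda'},\delta_\Lambda}$.

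Let $M$ be obtained by gluing the two handlebodies with $\phi$, and let $\rho$ be
an acyclic connection restricting to $x$. By the Mayer-Vietoris sequence, the two
Lagrangians are transverse. Torsion is multiplicative, and the torsion of $\Sigma$
is the symplectic volume \cite{Wit91}. Hence
\begin{equation}\label{closed}
\ip{\Psi',U^{pert}_\phi a\,\Psi}\doteq C_g\sqrt{\tau(M,\rho)}\;
e^{\beta\CS_{grav}(M)}\,Z^{AS}(M,\rho,a),
\end{equation}
where $C_g>0$ depends only on the genus.

\section{Varying the flat connection}

\subsection{Shifting a collar}
Let $D$ be a collar, $v\in V$ and $\alpha=\iota(v)$. Write $P\alpha\iota$ for the
form obtained by attaching $\alpha$, $\iota$ and one end of $P$ to a trivalent
vertex, and integrating over its position. Define $P\alpha P$ similarly. The
integrands vanish when this vertex is far from the free ends, as in Lemma
\ref{glue}. By the appendix, $P\alpha\iota$ is smooth and $P\alpha P$ is tame.

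Let $\eps^2=0$, and put
$$
D_v=(A+\eps\alpha,\ \ \iota+\eps P\alpha\iota,\ \ P+\eps P\alpha P).
$$
Since $P$ inverts $-B$, the last two forms are closed for the connection
$A+\eps\alpha$. The translation and reflection properties are preserved. When
$t_y-t_x$ is large, the integrated vertex must be near $x$ or near $y$, which
gives the long range formula. So $D_v$ is a collar over $\R[\eps]$.

Shifting by $v$ and then by $v'$ gives a sum over trees with at most one leg
$\iota(v)$ and one leg $\iota(v')$. This sum is symmetric, so
\begin{equation}\label{commute}
(D_v)_{v'}=(D_{v'})_v .
\end{equation}

Let $v^\flat=\Omega(v,\cdot)\in W$, so that $[v^\flat,G]=\nu\,\partial_vG$.

\begin{lemma}\label{shift}
Let $G$ be the operator of a cylinder between $D_-$ and $D_+$, possibly containing
a link. The operator of the same cylinder between $(D_-)_v$ and $(D_+)_v$ is
$G+\eps\,\partial_vG=e^{\eps v^\flat/\nu}Ge^{-\eps v^\flat/\nu}$.
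\end{lemma}

\begin{proof}
We first show that the graph with one vertex, one loop and one leg has weight
zero. This weight is additive under gluing. Reflecting the cylinder changes the
signs of both $P$ and $I$, so leaves the weight unchanged. Because collars are
symmetric under reflection, we can glue the cylinder to its reflection. The result
joins $D_-$ to itself, so without a link its amplitude is a constant. Twice the
weight is therefore zero.

Now choose a gauge fixing $(\iota,P)$ on the cylinder, and let $\alpha=\iota(v)$.
Put
$$
q_{ab}=I(\alpha,\iota_a,\iota_b),\quad Q=\tfrac12q_{ab}u^au^b,\quad
T^c_a=\pi^{cb}q_{ba},\quad\eta^{cd}=\tfrac14\pi^{ca}\pi^{db}q_{ab}.
$$
In $P\alpha\iota$ and $P\alpha P$, the integrated vertex may now also lie in the
middle of the cylinder. The long range formula computes these extra terms.

For $\iota_\eps=\iota+\eps P\alpha\iota$, it shows that $\iota_\eps$ agrees at the
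two ends with the forms of $(D_\mp)_v$ composed with $1\pm\frac\eps2T$. For
$P+\eps P\alpha P$, it gives the propagator of the shifted collar plus
$\eps\eta(\iota,\iota)$ when both points are in one end. When $t_y-t_x$ is large
it gives $\frac12\pi(\iota_\eps,\iota_\eps)+\eps\eta(\iota,\iota)$. Thus
$\iota_\eps$ and
$$
P_\eps=P+\eps\bigl(P\alpha P-\eta(\iota,\iota)\bigr)
$$
form a gauge fixing over $\R[\eps]$. Let $G+\eps\dot G$ be its amplitude. The
metaplectic operator needed at each end is $e^{\eps Q/2\nu}$, so the operator we
want is
$$
G+\eps\Bigl(\dot G+\frac{Q\star G+G\star Q}{2\nu}\Bigr)
=G+\eps\Bigl(\dot G+\frac Q\nu\,G+\frac\nu2\,\eta^{cd}\partial_c\partial_dG\Bigr).
$$

On the other hand, $\partial_vG$ is the sum over graphs with one marked leg
carrying $\alpha$. Consider the vertex at this leg. If it lies on the link, we get
the variation of the holonomy. If it carries one other leg, we get $P\alpha\iota$
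on a leg. If it carries two distinct edges, we get $P\alpha P$ on an edge or a
loop. These three cases add up to
$\dot G+\frac\nu2\eta^{cd}\partial_c\partial_dG$. If it carries two other legs we
get $QG/\nu$, and if it carries a loop we get zero.
\end{proof}

\subsection{The connection}
A tangent vector to $\M$ is represented by a shifted collar $D_v$. In the
trivialisation of $\HH$ given by $D_v$, put
$$
\nabla_v=\frac{\partial}{\partial\eps}-\frac{v^\flat}\nu .
$$
By Lemma \ref{shift}, this is independent of $D$. The same lemma shows that the
action of $\A$ and the operators $U^{pert}_\phi$ are horizontal. In the
trivialisation given by any smooth family of collars,
\begin{equation}\label{local}
\nabla_v=\partial_v-\nu^{-1}\bigl(v^\flat+\text{a real quadratic form}\bigr)
+O(h^{1/2}).
\end{equation}
We can compute the curvature in the trivialisation \eqref{commute}. It is
$$
\nu^{-2}[v^\flat,v'^\flat]=-\Omega(v,v')/\nu .
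$$

\begin{lemma}\label{horizontal}
The sections $\Psi$ and $\Psi'$ are horizontal along $L$.
\end{lemma}

\begin{proof}
If $J$ kills an element of $\HH_x$, the leading coefficient of that element is a
multiple of $\delta_\Lambda$. So the element is a multiple of $\Psi$. As $J$ kills
$\nabla\Psi$, we have $\nabla\Psi=\vartheta\Psi$ for a scalar $1$-form $\vartheta$
on $L$. This form is closed, because $L$ is Lagrangian.

The reducible locus in $SU(2)^g$ has codimension $2g-2\ge4$. So $L$ is connected
and simply connected, and $\vartheta=dF$.

If $\phi$ extends over $H$, then $U^{pert}_\phi\Psi(x)$ is a multiple of
$\Psi(\phi x)$ by a constant independent of $x$. Thus $\vartheta$ is invariant
under $\operatorname{Out}(\pi_1H)$. This group has finite abelianisation, so $F$
is invariant too. Goldman \cite{Gol} has shown that the group acts ergodically on
$L$ when $g\ge3$. Hence $F$ is constant. The same argument applies to $\Psi'$.
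\end{proof}

We now restore the classical action, by tensoring $\HH$ with the Chern-Simons line
bundle at level $r$ \cite{Fre}. Parallel transport in this line bundle is
$e^{S/\hbar}$, evaluated on a path of connections. Mapping classes act on it
preserving the connection, and a handlebody gives a horizontal section along $L$.
Our operators act in the direction of decreasing $t$, so its curvature is
$\Omega/\hbar$.

We keep the notation $\HH,\nabla,U^{pert},\Psi,\Psi'$ for the tensor products. The
right hand side of \eqref{closed} acquires the factor $e^{2\pi ir\CS(\rho)}$. The
curvature becomes
\begin{equation}\label{curv}
c\,\Omega,\qquad c=\hbar^{-1}-\nu^{-1}\in\R[[\hbar]].
\end{equation}

\section{Wave packets in the exact theory}

\subsection{}
We need only the following properties of the Witten-Reshetikhin-Turaev theory
\cite{RT,BHMV}.

There is a Hilbert space $\mathcal V_r$ on which $\A$ acts. A simple closed curve
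acts by a self-adjoint operator $-2\cos\theta$, where $\theta$ has eigenvalues
among $\pi k/r$ for $0<k<r$. In particular, each element of $\A$ is bounded
uniformly in $r$. The handlebody gives a vector $v_H$, of polynomially bounded
norm, with $Jv_H=0$.

A \emph{letter} is a non-separating simple closed curve $\gamma$ together with a
sign. Surgery on $\gamma\subset\Sigma\times\R$ with that framing gives the mapping
cylinder of a Dehn twist. Placing the surgery colour on $\gamma$ gives the unitary
operator
\begin{equation}\label{twist}
(\kappa e^{\hbar/4})^{\pm1}\exp(\pm\theta^2/\hbar),\qquad
\kappa=e^{3\pi i/4}e^{-3\hbar/4}.
\end{equation}
For a word $w=w_k\cdots w_1$, let $U_w$ be the product of these operators. We also
write $w$ for the mapping class, so that $U_wa=w(a)U_w$.

Let $M_w$ be the manifold obtained by inserting these cylinders between the two
handlebodies. Every Heegaard splitting of genus $g$ arises in this way. Let
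$\operatorname{sign}(w)$ be the signature of the trace of the surgeries. Then
\begin{equation}\label{heegaard}
Z_r(M_w,a)=\kappa^{-\operatorname{sign}(w)}\iip a,\qquad\text{where}\quad
\iip E=\ip{v_H,U_wE\,v_H}.
\end{equation}

\subsection{Wave packets}
The estimates in this section are locally uniform in smooth parameters, including
the point $x$. This is because each order in $h$ uses only finitely many relations
in $\A$, and these can be chosen to vary smoothly.

\begin{lemma}\label{estimate}
If $a\in\m^k$, then $\|a\varphi\|\le C\|(N_x+h)^{k/2}\varphi\|$ for all
$\varphi\in\mathcal V_r$, with $C$ independent of $r$.
\end{lemma}

\begin{proof}
As a left ideal, $\m^k$ is generated by the monomials of length $k$ in $h^{1/2}$
and the $y_j$. By induction it suffices to treat monomials $\mathbf y$ in the
$y_j$ alone. Now $\sum\mathbf y^*\mathbf y-N_x^k$ lies in $h\,\m^{k-1}\m^{k-1}$.
Apply the Cauchy-Schwarz inequality and the inductive hypothesis.
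\end{proof}

\begin{definition}
A wave packet at $x$ is a sequence $\varphi\in\mathcal V_r$ such that, for some
$\delta>0$ and $C$, we have $\|N_x^k\varphi\|=O(h^{\delta k-C})$ for all $k$.
\end{definition}

By the lemma, $\Ah_x$ acts on wave packets modulo negligible ones. A smooth
function of a curve operator acts through its Taylor series. The operator $U_w$
takes wave packets at $x$ to wave packets at $wx$.

A \emph{Hamiltonian} is a finite sum $f_t=\sum c_l(t)F_l$, where the $c_l$ are
real and each $F_l$ is a real smooth function of a simple closed curve. A
\emph{trajectory} is a Hamiltonian together with a path $x_t$ in $\M$ such that
$$
\frac d{dt}a(x_t)=\bigl(\hbar^{-1}[a,f_t]\bigr)(x_t)\qquad\text{for all }a\in\A.
$$
The $d\gamma_j$ span the cotangent spaces of $\M$. So every smooth family of paths
underlies a family of trajectories, and the possible Hamiltonians form a convex
set.

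The definition says that the derivation
$\mathsf D=\partial_t-\hbar^{-1}\ad f_t$ preserves $\m_{x_t}$. The equation
$\mathsf Da_t=0$ is then a linear differential equation on each finite dimensional
quotient $\A/\m^k$. It defines isomorphisms $\Ah_{x_0}\to\Ah_{x_t}$, which we call
\emph{transport}. The same applies to a constant path with $f=-iN_x$.

\begin{lemma}\label{propagate}
Let $a\mapsto a_t$ denote transport.
\begin{enumerate}
\item Along a trajectory, the unitary solution of $\hbar\dot E_t=f_tE_t$, $E_0=1$,
takes wave packets $\varphi$ at $x_0$ to wave packets at $x_t$. It satisfies
$E_ta\varphi\simeq a_tE_t\varphi$.
\item The same holds for $E_t=e^{-tN_x/h}$, uniformly for $0\le t\le1$.
\item For $h^{3/4}\le t\le1$ and $a\in\A$, the conclusions of (2) hold for an
arbitrary sequence $\varphi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that $f_t\in\A$. Then $\mathsf D(N+h)^k\in\m^{2k}$, where
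$N=N_{x_t}$. By Lemma \ref{estimate} and Gronwall's inequality, the expectation of
$(N+h)^k$ in $E_t\varphi$ grows at most by a constant factor. So $E_t\varphi$ is a
wave packet, with the same exponents. For a general Hamiltonian, replace each
$F_l$ by a Taylor polynomial at $x_t$. By Duhamel's formula this changes
$E_t\varphi$ by an arbitrarily high power of $h$.

Truncate $a_t$ modulo a high power of $\m$. Then $a_tE_t\varphi$ solves the
Schr\"odinger equation up to a high power of $h$, and Duhamel's formula completes
the proof of (1). Part (2) is proved in the same way, since $e^{-tN/h}$ is a
contraction commuting with $N$.

For (3), note that $\|N^kE_t\|=O(h^{k/4})$, so $E_t\varphi$ is a wave packet. Let
$\Pi$ be the spectral projection for $N\le h^{1/8}$. Part (2) applies to
$\Pi\varphi$. The operator $E_t(1-\Pi)$ is negligible. So is $E_ta(1-\Pi)$,
because $\|N^ka^*E_t\|=O(h^{k/4})$ by Lemma \ref{estimate}.
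\end{proof}

\subsection{Integration by parts}
Fix a word $w$, and let $J'=w^{-1}(J^*)$. For any operator $E$ we have
$\iip{Eb}=0=\iip{b'E}$ if $b\in J$ and $b'\in J'$. The classical functions of
$J+J'$ cut out the character variety of $M_w$. By a \emph{symbol} we mean a smooth
function on $\R$ with $F^{(j)}(t)=O(|t|^{-j})$ at infinity.

\begin{lemma}\label{parts}
Let $e,N\in\A$, with $N$ self-adjoint. Suppose that
$e^kN\in J+J'+h^{1/2}\A$ for some $k$. For each $m$ there is a $K$ such that
$$
\iip{a\,e^KF(h^{-1/4}N)}=O(h^m)
$$
for all $a\in\A$ and all symbols $F$ vanishing to order $K$ at zero.
\end{lemma}

\begin{proof}
Put $N_1=h^{-1/4}N$. We use the expansions
\begin{align*}
e^Kb&=\sum_j\binom Kj(\ad e)^j(b)\,e^{K-j},\\
F(N_1)\,b&=\sum_{j<p}\frac1{j!}(\ad N_1)^j(b)\,F^{(j)}(N_1)+O(h^{3p/4}).
\end{align*}
The second follows from Fourier inversion. Each $\ad e$ gains a factor $h$, and
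each $\ad N_1$ a factor $h^{3/4}$.

Write $F(t)=tF_1(t)$ and $e^kN=b+b'+h^{1/2}b''$, with $b\in J$ and $b'\in J'$. Our
expression is
$$
h^{-1/4}\iip{a\,e^{K-k}(b+b'+h^{1/2}b'')F_1(N_1)}.
$$
Move $b$ to the right end and $b'$ to the left end, where they give zero. In the
remaining terms, move the powers of $e$ back into place. Modulo $O(h^m)$, we
obtain a finite sum of expressions of the original form, with coefficients
$O(h^{1/4})$. In these, $K$ has dropped by an amount independent of $K$, $a$ and
$F$. Now iterate.
\end{proof}

\section{Comparison of the two theories}

\subsection{Routes}

\begin{definition}
A route with word $w=w_k\cdots w_1$ is a sequence of trajectories $(x^j_t,f^j_t)$,
for $0\le j\le k$ and $0\le t\le1$, such that
$$
x^0_0\in L,\qquad x^j_0=w_jx^{j-1}_1,\qquad x^k_1\in L .
$$
\end{definition}

Let $x=x_0^0$, and let $E^j$ be the time one evolution along the $j$th trajectory.
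The \emph{exact value} of the route is
$$
z=\ip{v_H,\ E^kU_{w_k}\cdots E^1U_{w_1}E^0\,e^{-N_x/h}\,v_H}.
$$
Its \emph{perturbative value} $z^{pert}$ is given by the same formula in $\HH$. We
use $\Psi$, $\Psi'$ and $U^{pert}$, and define evolution by the equation
$\hbar\nabla_t\psi=f_t\psi$. A metric on the cylinder of each letter is fixed once
and for all.

Let us check that this makes sense. By \eqref{local}, both $\nabla_t$ and
$f_t/\hbar$ contain a term linear in $u$, of order $h^{-1/2}$. These cancel, since
the commutator with $\nabla_t-f_t/\hbar$ is $\mathsf D$, which preserves $\m$. The
terms of order $h^{-1}$ are imaginary scalars. Those of order $1$ are a constant
and a generator of the metaplectic group. So the evolution is the product of a
phase $e^{\Phi/\hbar}$ with $\Phi$ real, a metaplectic operator, and an invertible
power series in $h^{1/2}$ with polynomial coefficients.

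To leading order, $N_x/h$ is a positive definite harmonic oscillator. So for $t>0$
the vector $e^{-tN_x/h}\Psi$ is an invertible series of the same kind, applied to
a rapidly decreasing Gaussian. Metaplectic operators preserve such Gaussians, and
each of them pairs non-trivially with every $\delta_\Lambda$. Thus $z^{pert}$ is a
phase times an invertible element of $\C[[h^{1/2}]]$.

We shall use the following observation repeatedly. Suppose that
$b_1,\dots,b_n,b'_1,\dots,b'_n\in\m\Ah_x$ have linearly independent differentials.
The ordered monomials with the $b'_j$ on the left and the $b_j$ on the right form
a topological basis of $\Ah_x$ over $\C[[h^{1/2}]]$. So each $a\in\Ah_x$ can be
written
\begin{equation}\label{expect}
a=\ip a+\sum b_j'a_j'+\sum a_jb_j,\qquad\ip a\in\C[[h^{1/2}]].
\end{equation}
Suppose the $b_j$ kill a vector and the $b'_j$ kill a covector. Then inserting $a$
between them multiplies their pairing by $\ip a$. This holds in either theory,
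with the same $\ip a$.

\subsection{Deforming a route}

\begin{proposition}\label{deform}
Under a smooth deformation of a route, $z/z^{pert}$ is multiplied by
$\exp(\pm c\int\Omega)$, modulo negligible sequences. The integral is over the
surface swept out in $\M$, and the sign depends only on how we orient it.
\end{proposition}

\begin{proof}
Let $s$ be the parameter. Let $\varphi_s\in\mathcal V_r$ and $\psi_s$ be the
vectors at the end of the route in the two theories. Regard $e^{-N_x/h}$ as a
first stage of the route, with $f=-iN_x$. Transport $\partial_sf_t$ from time $t$
to the end of the route, and integrate over $t$ and over all the stages. This
gives an element $k_s$ of the completed skein algebra at the end point.

Duhamel's formula and Lemma \ref{propagate} give
$$
\partial_s\varphi_s\simeq\hbar^{-1}k_s\varphi_s .
$$
In the first stage, the integrand is
$e^{-(1-t)N/h}(\partial_sN)e^{-tN/h}v_H$. Here we use part (2) of the lemma when
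$t\ge\frac12$, and part (3) when $t\le\frac12$.

In the perturbative theory, $\Psi$, $U^{pert}$ and the action of $\A$ are
horizontal. So the same formula, together with \eqref{curv}, gives
$$
\nabla_s\psi_s=\Bigl(\hbar^{-1}k_s+c\int\Omega(\partial_tx,\partial_sx)\,dt\Bigr)\psi_s .
$$

Choose $n$ elements of $J$ with independent differentials at $x$, and let $b_j$ be
their transports to the end of the route. These kill $\psi_s$, and by Lemma
\ref{propagate} they kill $\varphi_s$ up to a negligible error. Choose
$b'_j\in J^*$ similarly at the end point. The differentials of the $b_j$
annihilate a rapidly decreasing Gaussian, so they are complementary to the
complexification of any real Lagrangian. Thus \eqref{expect} applies.

Since $\Psi'$ is horizontal, we find
$$
\partial_sz\simeq\hbar^{-1}\ip{k_s}\,z,\qquad
\partial_sz^{pert}=\Bigl(\hbar^{-1}\ip{k_s}
+c\int\Omega(\partial_tx,\partial_sx)\,dt\Bigr)z^{pert}.
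$$
The second equation and the form of $z^{pert}$ show that $\hbar^{-1}\ip{k_s}$ has
bounded real part. So negligible errors remain negligible when we integrate the
first.
\end{proof}

\subsection{The contribution of an acyclic connection}
Let $\rho$ be an acyclic connection on $M_w$, restricting to $x\in L$. It
determines a route in which all paths are constant and all Hamiltonians vanish.
Let $R=z/z^{pert}$ for this route. Let $e$ be as in theorem A.

\begin{proposition}\label{localise}
For every $a\in\A$ and $m$, and all sufficiently large $K$,
$$
\iip{a\,p_K(e)}=R\,\ip{\Psi',U_w^{pert}a\,\Psi}+O(h^m).
$$
\end{proposition}

\begin{proof}
Put $N=N_x$. By transversality, the classical functions of $J+J'$ generate the
maximal ideal locally at $x$. By the Nullstellensatz, $e$ and $N$ satisfy the
hypothesis of Lemma \ref{parts}. Let $\chi$ be a compactly supported function
equal to $1$ near zero, and put
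$$
\iip a_x=\iip{a\,\chi(h^{-1/4}N)}.
$$

If $F$ is a Schwartz function, $F(h^{-1/4}N)v_H$ is a wave packet. As
$p_K(e)-1\in\m^K$, we may insert or remove $p_K(e)$ in front of it, with error
$O(h^m)$. As $p_K(e)$ is divisible by $e^K$, Lemma \ref{parts} then gives
\begin{align}
\iip{a\,p_K(e)}&=\iip a_x+O(h^m),\label{loc1}\\
\iip{a\,F(h^{-1/4}N)}&\simeq\sum_j\frac{F^{(j)}(0)}{j!}\,h^{-j/4}\iip{aN^j}_x .
\label{loc2}
\end{align}

The functional $\iip\cdot_x$ extends to $\Ah_x$ and kills $J'$. It also kills $J$,
up to negligible errors. Indeed, commuting an element of $J$ through $\chi$
produces derivatives of $\chi$, and these contribute nothing by \eqref{loc2}. So
\eqref{expect} shows that
$$
\iip a_x\simeq R_0\,\ip{\Psi',U_w^{pert}a\,\Psi}
$$
for a sequence $R_0$ independent of $a$. It remains to show that $R_0\simeq R$.

Let $z(t)=\iip{e^{-tN/h}}$, and let $z^{pert}(t)$ be its perturbative counterpart.
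The linear part of the transport of $J$ is complementary to that of $J'$ for all
$0\le t\le1$. For $t>0$ this was shown above, and for $t=0$ it is transversality.
So the coefficients of $z^{pert}(t)$ are non-degenerate Gaussian integrals. They
are smooth on $[0,1]$, and the leading one is nowhere zero.

Apply \eqref{loc2} to a function equal to $e^{-t}$ on $[0,\infty)$, and compare
with the Taylor expansion of $z^{pert}$ at zero. This gives
$z(h^{3/4})\simeq R_0\,z^{pert}(h^{3/4})$. On the interval $[h^{3/4},1]$, Lemma
\ref{propagate}(3) and \eqref{expect} show that $z$ and $z^{pert}$ satisfy the
same linear differential equation, up to negligible errors. Its coefficient is
bounded, being the logarithmic derivative of $z^{pert}$. Hence
$z(1)\simeq R_0\,z^{pert}(1)$.
\end{proof}

In particular, $Z_r(M,a\,p_K(e))$ has a limit modulo negligible sequences as
$K\to\infty$. We denote it by $Z_r^\rho(M,a)$.

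\section{Proof of theorem A}

\subsection{An example}
Let $M_0$ be a torus bundle over the circle whose monodromy $\phi$ has order six.
It has a flat metric, and $\det(1-\phi)=1$, $\det(1+\phi)=3$.

The eigenvalues of a representation of $\pi_1M_0$ on the fibre form a character of
$\Z^2$ which $\phi$ either fixes or inverts. This character is therefore trivial
or of order three. In the second case the representation is unique up to
conjugacy. Its image is the binary dihedral group of order $12$, and we call it
$\rho_0$.

Let $\gamma$ be a curve in the fibre which meets $\phi(\gamma)$ once. Then
$e=(\gamma+2)/3$ is $1$ at $\rho_0$ and $0$ at every other character.

\begin{lemma}\label{example}
The connection $\rho_0$ is acyclic, with $\tau=4/3$ and $3\CS(\rho_0)=0$. Its
amplitude in the flat metric is $1$. For one orientation of $M_0$ and some integer
$j$,
$$
Z_r^{\rho_0}(M_0)\doteq3^{-1/2}\,e^{-2\pi ir/3}\,e^{j\hbar/4}.
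$$
\end{lemma}

\begin{proof}
The root spaces of $\g$ have no cohomology on the fibre. With coefficients in the
Cartan subalgebra, the monodromy acts on $H^0,H^1,H^2$ by $-1,-\phi,-1$. So
$\rho_0$ is acyclic, and $\tau=2\cdot2/3$.

The third homology of the image of $\rho_0$ is $\Z/12$, and its $2$-part is
detected in the quotient group $\Z/4$. The map $\pi_1M_0\to\Z/4$ factors through
$\Z$. So the class of $M_0$ is killed by $3$, and hence so is $\CS(\rho_0)$.

The Hodge propagator is built from the heat kernel. This is a sum, over deck
transformations $\delta$, of forms pulled back by $(x,y)\mapsto x-\delta y$. It
follows that the propagator is killed by contraction with the parallel vector
field normal to the fibres, acting on both points at once. A form of top degree
with this property is zero. So every non-empty graph has weight zero.

Finally, $Z_r(M_0,p_K(e))$ is a power of $\kappa$ times the trace of $p_K(e)ST$ on
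the space attached to the torus. Here $S_{kl}=\sqrt{2/r}\sin(\pi kl/r)$, and $T$
is diagonal with entries $e^{\hbar(k^2-1)/4}$. This trace is
$$
\frac{e^{-\hbar/4}}{4i}\sqrt{\frac2r}\sum_{k\bmod2r}
p_K\Bigl(\frac{2-2\cos(\pi k/r)}3\Bigr)
\bigl(e^{3\pi ik^2/2r}-e^{-\pi ik^2/2r}\bigr).
$$
Apply Poisson summation and stationary phase. The factor $p_K$ vanishes to high
order at the stationary point $k=0$. The only other stationary points are
$k=\pm2r/3$, for the first exponential. There $p_K$ is $1$ to high order, and each
point contributes $\sqrt{2r/3}\,e^{\pi i/4}e^{-2\pi ir/3}$ to the sum.
\end{proof}

Stabilising a Heegaard splitting does not affect the statement of theorem A. So we
may take $g$ so large that $M_0$ has a splitting of genus $g$, with $\gamma$ lying
on the Heegaard surface and having the framing of the surface.

By Lemma \ref{example} and Proposition \ref{localise}, there is then a route for
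which $z/z^{pert}$ is invertible modulo negligible sequences. In particular there
is a non-negligible wave packet at some point of $\M$. By Lemma \ref{propagate},
there is one at every point.

\subsection{The coupling constant}\label{sec:level}
The space $\M$ is the moduli space of stable bundles of rank two with trivial
determinant. For $g\ge3$ it is connected and simply connected \cite{DU}. Its
complement in the projective moduli space of semistable bundles has codimension at
least two, so it contains a compact complex curve. As $\pm\Omega$ is a K\"ahler
form, $\Omega$ is not exact. By the Hurewicz theorem, it has non-zero integral
over some sphere.

Take the route just found, and deform one of its paths around this sphere and back
to itself. By Proposition \ref{deform}, $\exp(c\int_{S^2}\Omega)\doteq1$. Since
$c\in\R[[\hbar]]$, this forces $c=0$. That is,
$$
\nu=\hbar .
$$

Proposition \ref{deform} now says that $z/z^{pert}$ is invariant under
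deformation. Since $\M$ is simply connected and $L$ is connected, any two routes
with the same word can be deformed into one another. So, up to $\doteq$, the ratio
depends only on the word. We call it $R(w)$.

\subsection{Dehn twists}

\begin{lemma}\label{mult}
There is an invertible sequence $d_1(w_j)$ for each letter $w_j$, such that
$R(w)\doteq R(\emptyset)\prod_jd_1(w_j)$ for all words $w$.
\end{lemma}

\begin{proof}
Given a letter with curve $\gamma$, choose $x\in\M$ with trivial holonomy along
$\gamma$. The Dehn twist fixes $x$. Near $\gamma=-2$, the operator $\theta^2$ is a
smooth function $F(\gamma)$. As $x$ is a minimum of $\gamma$, the constant path at
$x$ is a trajectory for $\pm F(\gamma)$. By \eqref{twist}, the operator of the
letter acts on wave packets at $x$ as a scalar times the evolution along this
trajectory.

The action of $\Ah_x\cong W$ on wave packets is faithful. Indeed, its kernel is a
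proper two-sided ideal which is closed under division by $h^{1/2}$. It is
therefore closed under the derivatives $\partial_a$. A non-zero ideal with these
properties contains a unit.

It follows that the Dehn twist and transport along the trajectory are the same
automorphism of $\Ah_x$. So on $\HH_x$, the perturbative operator of the letter
and the evolution differ by an operator commuting with $W$. This operator is a
scalar.

Now choose a route with word $w$ in which each letter is applied at the point
chosen for it. Replace each letter by its constant trajectory. After
reparametrising time, we get a route with empty word. In each theory, the value
has changed by a product of scalars depending only on the letters.
\end{proof}

\subsection{Completion of the proof}
The trace of the surgeries of $w$ is the union of one piece for each letter and a
product for each handlebody. Choose a metric on each piece, so that it is a
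product near the sides. This shows that $\CS_{grav}(M_w)+3\operatorname{sign}(w)$
is a constant plus a sum of contributions from the letters.

Combine this with \eqref{closed}, \eqref{heegaard}, Proposition \ref{localise} and
Lemma \ref{mult}. For every acyclic $\rho$ on $M_w$, we get
$$
Z_r^\rho(M_w,a)\simeq\mathcal R(M_w,\rho)\,\sqrt{\tau(M_w,\rho)}\;
e^{2\pi ir\CS(\rho)}\,Z^{AS}(M_w,\rho,a),
$$
where $\mathcal R$ is independent of $a$ and has the form
$$
\mathcal R(M_w,\rho)\doteq\mathcal R_g\;d_0^{\,\operatorname{sign}(w)}\prod_jd(w_j),
\qquad d_0=\kappa^{-1}e^{-3\beta}.
$$
Here $\mathcal R_g$ depends only on the genus, and $d(w_j)$ only on the letter.
The example shows that $\mathcal R_g$ is invertible.

Append a relator of the mapping class group to a word for $M_0$. This does not
change $\mathcal R$. By Novikov additivity, it changes $\operatorname{sign}(w)$ by
the signature of the achiral Lefschetz fibration defined by the relator. These
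signatures are computed in \cite{EN}:
\begin{center}
\begin{tabular}{l|c|c}
relator & algebraic length & signature\\ \hline
cancellation, braid & $0$ & $0$\\
lantern & $1$ & $-1$\\
hyperelliptic & $8g+4$ & $-4g-4$
\end{tabular}
\end{center}
Since $g\ge3$, all of them can be written using non-separating curves.

The first row shows that all right-handed twists have the same constant $d$, and
that left-handed twists have constant $d^{-1}$. The second gives $d\doteq d_0$,
and the third gives $d_0^{4g+4}\doteq1$. But $d_0$ is a power series whose
constant term is an eighth root of unity. Hence $d\doteq d_0\doteq1$. Thus
$\mathcal R(M,\rho)\doteq\mathcal R_g$ for every $M$ with a splitting of genus $g$
and every acyclic $\rho$.

By Lemma \ref{example},
$$
\mathcal R(M_0,\rho_0)\doteq\tfrac12\,e^{2\pi ikr/3}E
$$
for some integer $k$ and some $E\in1+\hbar\C[[\hbar]]$. Reversing the orientation
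of $M_0$ conjugates $Z_r^{\rho_0}$, and changes the signs of $\CS$ and
$\CS_{grav}$. It therefore replaces this expression by
$\frac12e^{-2\pi ikr/3}E^{-1}$. The two must agree, so $3$ divides $k$ and $E=1$.
Thus $\mathcal R_g\doteq\frac12$, which proves theorem A. \qed

\section{Proof of theorem B}

\subsection{}
Every integral homology sphere is obtained by $\pm1$ surgery on a boundary link
$\mathcal L\subset S^3$ \cite{Mat}. Let $\mu_1,\dots,\mu_l$ be the meridians of
$\mathcal L$. Choose a Heegaard surface for $M$ which contains them as disjoint
curves, and induces their zero framings.

The trivial character is isolated, because $H^1(M,\C)=0$. So the $SU(2)$
characters of $M$ are finitely many isolated points of the complex character
variety. Let $Y$ be the rest of this variety.

Choose $f\in\A$ whose classical function is constant on $Y$, and takes other,
distinct values at the $SU(2)$ characters. For each such character $\rho$ we can
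take $e_\rho$ to be a polynomial in $f$. Then $1-\sum_\rho p_K(e_\rho)$ is
divisible by $e_Y^K$, where $e_Y=\prod_\rho(f-f(\rho))$. Theorem A deals with the
irreducible $\rho$. It remains to treat $Y$ and the trivial character.

\subsection{Non-unitary characters}
Let $N=\sum b_j^*b_j$, where the classical functions of the $b_j$ cut out $Y$. A
power of $N$ satisfies the hypothesis of Lemma \ref{parts}, with $e=e_Y$. We claim
that $N$ is bounded below by a positive constant for large $r$. Given this, we
apply the lemma with $F=1-\chi$. It shows that $\iip{a\,e_Y^K}=O(h^m)$ for large
$K$, so $Y$ contributes nothing.

If the claim fails, there are unit vectors on which the expectation of $N$ tends
to zero. A limit of these expectations is a state on the commutative algebra
$\A/h^{1/2}$. By the spectral theorem, we obtain a real character in $Y$ for which
every simple closed curve on $\Sigma$ has trace in $[-2,2]$.

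A real character comes from $SU(2)$ or from $SL_2(\R)$. In the second case, choose
generators of $\pi_1\Sigma$ which are simple loops, any two of them crossing once.
Their commutators are simple, so have trace at most $2$. But in $SL_2(\R)$, a
commutator with a non-hyperbolic element has trace at least $2$, with equality
only if the two elements share an eigenvector. So the generators either lie in one
conjugate of $SO(2)$, or are all $\pm$ unipotent with a common eigenvector. In
every case the character is unitary, which contradicts the definition of $Y$.

\subsection{The trivial character}
Let $e$ be the element attached to the trivial character. Lemma \ref{parts}
applies with $N=(\sum(\mu_j+2))^k$ for some $k$. So we may insert
$\chi(h^{-1/4}N)$ into $Z_r(M,p_K(e))$, with error $O(h^m)$.

The $\mu_j$ are isotopic to the cores of the surgery. We can therefore regard each
link $\mathcal L'$ occurring in $p_K(e)$ as a link in $S^3\setminus\mathcal L$.
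Let $\mathsf J(\mathbf n)=\sum_p\mathsf J_p(\mathbf n)\hbar^p$ be the coloured
Jones polynomial of $\mathcal L\cup\mathcal L'$, where $\mathcal L$ has zero
framing and colours of dimensions $n_j$. The surgery formula expresses our
invariant in terms of the sums
\begin{equation}\label{surgery}
\sum_{0<n_j<r}\chi_r(\mathbf n)\,\mathsf J(\mathbf n)
\prod_j[n_j]\,e^{\pm\hbar(n_j^2-1)/4},
\end{equation}
where $[n]$ is the quantum integer. Each sum is to be divided by the corresponding
sum for the unlink, and multiplied by $\sqrt{2/r}\sin(\pi/r)$. Since $\mu_j$ acts
by $-2\cos(\pi n_j/r)$, the factor $\chi_r$ is a smooth cut-off at scale
$n:=\max n_j\sim r^{1-1/8k}$.

The coefficient $\mathsf J_p$ is a polynomial, odd in each $n_j$, of degree at
most $p+l$; compare \cite{Roz97}. To see this, use the Kontsevich integral. A
connected diagram has no more legs on $\mathcal L$ than its degree, unless it is a
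tree with all its legs on $\mathcal L$. Such trees do not occur, because the
Milnor invariants of a boundary link vanish \cite{HM}.

Next we bound $\mathsf J_p$, in the manner of Garoufalidis and L\^e \cite{GL}. By
the $R$-matrix state sum, $\mathsf J$ is a Laurent polynomial in $e^{\hbar/4}$ of
degree $O(n^2)$, and the absolute values of its coefficients have sum $e^{O(n)}$.
Cauchy's estimate on $|\hbar|=1/n$ gives $|\mathsf J_p|\le e^{Cn}n^p$. When
$n>p+l+1$, we instead apply Newton interpolation to the values with all
$n_j\le p+l+1$. In both cases we obtain
$$
|\mathsf J_p(\mathbf n)|\le(Cn)^{p+l}.
$$

On the support of $\chi_r$, the product $nh$ is bounded by a positive power of
$h$. So we may expand \eqref{surgery} term by term. The scale of the cut-off
exceeds $r^{1/2}$ by a power of $r$. Hence Poisson summation replaces the sum of
each term by the corresponding Gaussian integral, with negligible error. After
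normalisation, $\mathsf J_p\hbar^p$ contributes $O(h^{p/2})$. When $\mathcal L'$
is empty, the resulting series is Rozansky's formula for the Ohtsuki series
\cite{Roz97,Roz98}.

Finally, $p_K(e)-1$ lies in the $K$th power of the ideal of the trivial character.
So it is a sum of terms $h^{(K-j)/2}\,a\,(\gamma_{i_1}+2)\cdots(\gamma_{i_j}+2)$.
In such a term, only diagrams with a leg on each of the $j$ curves survive, so
$\mathsf J_p=0$ for $p<j/2$. Thus $p_K(e)-1$ contributes $O(h^{K/4})$. Letting
$K\to\infty$ proves theorem B. \qed

\section*{Appendix}

Here we prove the properties of tame forms used above.

\begin{ulemma}
\begin{enumerate}
\item Tame forms compute the cohomology of $X\times X$, with or without compact
supports.
\item Feynman integrals with compact support converge absolutely. Stokes' theorem
holds for them, and the small part of $P$ can be dropped on any face where its
edge collapses.
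\item The form $P\alpha\iota$ is smooth. The form $P\alpha P$ is tame, and its
restriction to the diagonal is the integral over $z$ of $P(x,z)\alpha(z)P(z,x)$.
\end{enumerate}
\end{ulemma}

\begin{proof}
Near the diagonal, integration from $\varrho=0$ is a contracting homotopy for the
complex of small forms. The quotient of the tame forms by the small forms is the
de Rham complex of the diagonal. So tame forms are a fine resolution of the local
system, which proves (1).

On the compactified configuration space, the length of an edge is a positive
smooth function times the product of the defining functions of the faces where the
edge collapses. So a small form pulls back to a form which has logarithmic poles
only along faces where it also decays like a positive power. This proves (2).

In (3), the first statement holds because vector fields on $X$ lift to vector
fields tangent to the boundary of the blow-up. For the second, work in
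coordinates, with $\varrho=|y-x|$. Split the integral over $z$ by a partition of
unity.

Where $|z-x|\le3\varrho$, put $z=x+\varrho z'$. The domain of $z'$ is compact, and
the integral is its value at $\varrho=0$ plus a small form.

Where $|z-x|\ge2\varrho$, put $a=|z-x|$ and $b=\varrho/a$. We must integrate along
the curves $ab=\varrho$. The integrand is smooth in $b$. The terms which
contribute have the forms
$$
f_1\,\frac{da}a,\qquad f_2\,db,\qquad f_3\,\frac{da}a\wedge db,
$$
where $f_1$, $f_3$ and $f_2-f_2|_{a=0}$ are $O(a^\eps)$, and we may take $\eps<1$.
Their integrals are respectively
$$
\int f_1|_{b=0}\,\frac{da}a+O(\varrho^\eps),\qquad
\int f_2|_{a=0}\,db+O(\varrho^\eps),\qquad
O(\varrho^\eps)\,\frac{d\varrho}\varrho .
$$
The same estimates hold for tangential derivatives.

Thus, modulo small forms, $P\alpha P$ is the sum of two boundary integrals. In the
first, $x=y$ and $z$ is arbitrary. This gives the stated form on the diagonal. In
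the second, all three points coincide, and we integrate over $z'\in\R^3$. Only the
term containing two factors of $\omega$ has high enough degree, and it vanishes by
Kontsevich's involution.
\end{proof}

\end{document}
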